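\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\cod}{cod}
\DeclareMathOperator{\divv}{div}
\newcommand{\LL}{\mathbf L}
\newcommand{\KK}{\mathbf K}
\newcommand{\TT}{\mathbf T}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\NN}{\mathbf N}
\newcommand{\PP}{\mathbf P}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\C}{\mathscr C}
\newcommand{\D}{\mathscr D}
\newcommand{\E}{\mathscr E}
\newcommand{\M}{\mathscr M}
\newcommand{\N}{\mathscr N}
\newcommand{\Sc}{\mathscr S}
\newcommand{\nn}{\mathbf n}
\newcommand{\dd}{\mathbf d}
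\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{theoremintro}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[A motivic Poisson formula for reductive groups]{A motivic Poisson formula for split reductive groups\\ with an application to curves on group compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish an asymptotic Poisson formula, with values in the Grothendieck ring of varieties, for split reductive groups over function fields of characteristic zero. We deduce the motivic Batyrev--Manin--Peyre principle, with equidistribution, for curves of any genus on every smooth projective bi-equivariant compactification of such a group. Convergence holds for the dimensional filtration.
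\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Many of the known cases of Manin's conjecture concern compactifications of linear algebraic groups, whose rational points can be counted by harmonic analysis. In the motivic version of the problem, the number of points is replaced by the class of a moduli space of curves. There, to our knowledge, only commutative groups have been treated: vector groups \cite{HK09,CLL16,Bil23} and split tori \cite{BF26}.

This paper treats all split reductive groups. We obtain a positive answer to Peyre's stabilisation question, in the dimensional completion of the Grothendieck ring, for all their smooth projective bi-equivariant compactifications. These include the wonderful compactifications of the adjoint groups of all types.

\subsection*{The classical setting}
Let $G$ be a reductive group over a global field $F$, and let $\Phi$ be the characteristic function of a set of adelic points of given height. The number of rational points in this set is the value at $(1,1)$ of the kernel
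\[
(x,y)\longmapsto\sum_{\gamma\in G(F)}\Phi(x^{-1}\gamma y).
\]
For a torus, the spectral expansion of the kernel is the Poisson formula used by Batyrev and Tschinkel \cite{BT98}. In general the one-dimensional automorphic representations give the main term, and the others are controlled by bounds on Hecke eigenvalues. This is how wonderful compactifications over number fields were treated in \cite{STT07} and \cite{GMO08}. Much more general results over number fields have recently been obtained in \cite{TTT26}.

\subsection*{Moduli spaces of curves and equidistribution}
Let $k$ be a field of characteristic zero. Let $\C$ be a smooth, projective and geometrically irreducible $k$-curve of genus $g$ carrying a divisor of degree one. We write $\M_k=\mathrm K_0\mathbf{Var}_k[\LL^{-1}]$, and $\widehat{\M_k}$ for its completion with respect to the dimensional filtration. The notation $O(\LL^e)$ stands for a class of virtual dimension at most $e$.

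Let $X$ be a smooth projective variety and $X^\circ$ a dense open subset. Let $\Sc\subset\C$ be a finite subscheme of length $s\geqslant 0$, and $W\subset\Hom(\Sc,X)$ a constructible set. For $\delta\in\Pic(X)^\vee$, we denote by
\[
\Hom^\delta(\C,X\mid W)_{X^\circ}
\]
the space of morphisms of multidegree $\delta$ which meet $X^\circ$ and whose restriction to $\Sc$ lies in $W$.

Suppose that $X$ is Fano-like and that $\Sc$ is empty. Peyre asked whether the class of this space, divided by $\LL^{\delta\cdot\omega_X^{-1}}$, converges in $\widehat{\M_k}$ when $\delta$ moves deep inside the dual of the effective cone; see \cite[Question 5.4]{Pey21} and \cite[Question 1]{Fai25a}. Faisant's equidistribution principle \cite{Fai25a} predicts the limit for all $\Sc$ and $W$.

\subsection*{Group compactifications and main results}
Let $G$ be a split connected reductive $k$-group of dimension $n$ and rank $r$. Fix a split maximal torus $T$ and opposite maximal unipotent subgroups $U,U^-$ normalised by $T$. Let $X$ be a smooth projective compactification of $G$ to which the action of $G\times G$ extends, and let $b$ be its Picard rank.

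Let $\D$ be the set of irreducible components of the complement in $X$ of the big cell $\Omega=UTU^-$, and put
\[
d(\delta)=\min_{D\in\D}\ \delta\cdot D .
\]
This number tends to infinity when $\delta$ moves deep inside the dual of the effective cone.

\begin{theoremintro}[Multi-height stabilisation and equidistribution]\label{thm:main}
There are $\varepsilon,c>0$, depending only on $G$, $X$ and $\C$, such that for all $\Sc$, $W$ and $\delta$ with $d(\delta)\geqslant0$,
\[
\big[\Hom^\delta(\C,X\mid W)_G\big]\,\LL^{-\delta\cdot\omega_X^{-1}}
=\mathfrak c(W)+O\big(\LL^{-\varepsilon d(\delta)+c(s+1)}\big)
\]
in $\widehat{\M_k}$, where
\[
\mathfrak c(W)=\LL^{n(1-g)}
\left(\frac{[\Pic^0(\C)]\,\LL^{1-g}}{\LL-1}\cdot\frac{[\Hom(\Sc,\Gm)]}{\LL^s}\right)^{b}
\frac{[W]}{\LL^{ns}}
\prod_{v\in\C\setminus\Sc}(1-\LL^{-1})^b\frac{[X]}{\LL^n}.
\]
\end{theoremintro}

For $G=T$ and $\Sc=\varnothing$, this is the stabilisation theorem of \cite{BF26}. The boundary of $X$ is not required to have normal crossings, and the length of $\Sc$ may grow linearly with $d(\delta)$. We do not control classes near the boundary of the cone, so we claim no analogue of the meromorphic continuation theorem of \cite{BF26}.

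Let $F=k(\C)$, and let $\Phi_\delta$ be the characteristic function of the set of adelic points of $G$ which have multidegree $\delta$ and satisfy $W$. The sum of $\Phi_\delta$ over $G(F)$ is the class of the moduli space above. Theorem \ref{thm:main} is deduced from the following formula, whose right-hand side is defined in Section \ref{sec:poisson}.

\begin{theoremintro}[Motivic Poisson formula]\label{thm:poisson}
With the same notation, the difference
\[
\sum_{\gamma\in G(F)}\Phi_\delta(\gamma)\;-\;
\LL^{(n-r)(1-g)}\sum_{\tau\in T(F)}\int_{U(\A)\times U^-(\A)}\Phi_\delta(u\tau u'^{-1})\,\mathrm du\,\mathrm du'
\]
is $O\big(\LL^{\delta\cdot\omega_X^{-1}-\varepsilon d(\delta)+c(s+1)}\big)$.
\end{theoremintro}

\subsection*{Relation with earlier works}

\subsubsection*{Known cases of the principle}
Split toric varieties are treated in \cite{Bou09,BDH22,Fai25a,Fai25b,BF26}, certain toric fibrations in \cite{Fai25a}, and split quintic del Pezzo surfaces in \cite{BFG26}. For flag varieties, Kapranov proved the rationality of the motivic Eisenstein series \cite{Kap00}. For compactifications of vector groups \cite{Bil23,Fai23} and for hypersurfaces of low degree \cite{BB23,Bur26}, convergence is known for the filtration by Hodge-theoretic weights.

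\subsubsection*{Weights and dimension}
The distinction between the two filtrations matters here. Estimates for the weight only see the Hodge realisation, and they benefit from square-root cancellation. The dimension does not: the class $1+\LL-[E]$ of the first cohomology of an elliptic curve has half the weight of $1+\LL$, but the same dimension. These two classes are the models for a cuspidal Hecke eigenvalue of $\mathrm{PGL}_2$ and for the trivial one. Thus even a motivic Ramanujan bound would not give Theorem \ref{thm:main}, and the cancellation has to come from elsewhere.

\subsection*{Main ideas}
We obtain the cancellation by moving the poles of $\gamma\in G(F)$ along the curve. The central result, Theorem \ref{thm:invariance}, says that the motivic kernel is asymptotically invariant under unipotent adelic translations of $x$ and $y$. It plays the role of the statement that only one-dimensional representations contribute. Averaging the kernel then gives Theorem \ref{thm:poisson}.

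Each boundary divisor of $X$ determines a cocharacter $\lambda$, and hence the unipotent radical $N$ of a parabolic subgroup. We multiply $\gamma$ by elements of $N(F)\lambda(F^\times)$ which move its poles of type $\lambda$ and leave the other poles in place. For a suitable $\lambda$, these moves are parametrised, modulo a central root subgroup of $N$, by sections of a vector bundle. They can therefore be counted by Riemann--Roch. The central subgroup is then dealt with by a Radon transform. This last step fails when $G$ has a symplectic direct factor, and for such a factor we move the poles with transvections instead.

Several ingredients are borrowed. The treatment of the central subgroup is a form of the root exchange used in the theory of automorphic forms, see for instance \cite{GRS11}. Our sieve uses the inclusion--exclusion of Vakil and Wood \cite{VW15}. The symplectic case is inspired by summation along $\PP^1$-bundles as in \cite{Kap00}, applied to translates of long root subgroups, which are the curves studied in \cite{BrF15}. Summing over a torus while integrating over a unipotent group is also how the main term for solvable groups is obtained in \cite{TTT26}.

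\subsection*{Organisation of the paper}
Section \ref{sec:rings} collects counting tools. Section \ref{sec:geometry} describes the boundary of $X$ and introduces the motivic kernel, whose invariance is proved in Section \ref{sec:invariance}. Theorem \ref{thm:poisson} is proved in Section \ref{sec:poisson} and Theorem \ref{thm:main} in Section \ref{sec:torus}.

\subsection*{Notations and conventions}
We often work over an arbitrary extension $K$ of $k$. We then write $F=K(\C)$, and $\A$ for its ring of ad\`eles. At a place $v$ we have the completion $F_v$, its ring of integers $\OO_v$ and a local parameter $t$. For a finite set $S$ of places, $F_S$ and $\OO_S$ denote the corresponding products. We put $\KK_v=G(\OO_v)$ and $\KK=\prod_v\KK_v$, and we let $\KK^\Sc$ be the kernel of $\KK\to G(\Sc)$. The canonical bundle of $\C$ is $\omega$.

Constructible sets are described by their geometric points, and places attached to such a point are geometric points of $\C$. Since the characteristic is zero, constructible bijections preserve classes. The letters $\varepsilon$ and $c$ denote positive constants which may change from line to line. These, and the constants implied by numerical $O$-symbols, depend only on $G$, $X$ and $\C$.

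\section{Grothendieck rings}\label{sec:rings}

\subsection{Sums and estimates}
Let $Y$ be a $K$-variety and $\mathfrak a\in\M_Y$. We write $\mathfrak a=O(\LL^e)$ if $\mathfrak a$ is an integral combination of classes $[Z]\LL^{-i}$ such that the fibres of $Z\to Y$ have dimension at most $e+i$. The image of $\mathfrak a$ in $\M_K$ is written $\sum_{y\in Y}\mathfrak a_y$.

The virtual Poincar\'e polynomial of a $K$-variety $Z$ has degree $2\dim Z$. Its leading coefficient is the number of geometric components of that dimension \cite[Chap.~2]{CLNS18}. In particular $[Z]=O(\LL^e)$ if and only if $\dim Z\leqslant e$.

\begin{lemma}\label{lem:pointwise}
If $\mathfrak a_y=O(\LL^e)$ in $\M_{\kappa(y)}$ for every schematic point $y\in Y$, then $\mathfrak a=O(\LL^e)$ and $\sum_y\mathfrak a_y=O(\LL^{e+\dim Y})$. If every $\mathfrak a_y$ vanishes, so does $\mathfrak a$.
\end{lemma}

\begin{proof}
A relation at a generic point spreads out to an open neighbourhood. We conclude by Noetherian induction, as in \cite[Lemma 1.1.8]{CLL16}.
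\end{proof}

The next lemma is a form of double counting.

\begin{lemma}\label{lem:transport}
Let $Z\to Y_i\to B$, for $i=1,2$, be constructible maps with the same composite, where $\dim Y_i\leqslant e$. Let $\chi:B\to\ZZ$ be constructible, let $\mathfrak e=1+O(\LL^{-1})$ in $\M_B$, and let $m\geqslant1$. Suppose that
\[
[Z_y]\,\LL^{-\chi(\beta)}=\mathfrak e_\beta+O(\LL^{-m})
\]
for every point $y$ of $Y_1$ or $Y_2$, with image $\beta\in B$. Then $[Y_1]-[Y_2]=O(\LL^{e-m})$.
\end{lemma}

\begin{proof}
Put $\mathfrak e'=\sum_{l<m}(1-\mathfrak e)^l$. By Lemma \ref{lem:pointwise}, $[Z]\LL^{-\chi}\mathfrak e'=1+O(\LL^{-m})$ in $\M_{Y_i}$. The image of the left-hand side in $\M_K$ does not depend on $i$.
\end{proof}

\subsection{A squarefree sieve}
A vector bundle $\E$ on $\C_K$ is called \emph{$m$-positive} if $H^1(\E(-D))=0$ for every effective geometric divisor $D$ of degree at most $2m$.

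Let $S\neq\varnothing$ and $\Sigma$ be disjoint reduced divisors, and let $\E\to\mathscr L$ be a quotient line bundle. Let $A$ be the set of rational sections of $\E$ which are regular outside $S$ and lie in a given coset of $\E\otimes\OO_S$ in $\E\otimes F_S$. We assume that the image $\bar\sigma$ in $\mathscr L$ of every $\sigma\in A$ is non-zero.

A geometric point $v\notin S$ is \emph{bad} for $\sigma$ if $v\in\Sigma$ and $\bar\sigma(v)=0$, or if $v\notin\Sigma$ and $\bar\sigma$ has a multiple zero at $v$. We also use a \emph{strict variant}, for $\E$ of rank at least two, in which the zeros of $\sigma$ are declared bad as well. Let $A^\circ$ be the set of sections without bad points.

\begin{lemma}\label{lem:sieve}
Let $m\geqslant1$. There is a class $\mathfrak e=1+O(\LL^{-1})$ over the space of divisors $\Sigma$ of given degree, depending only on $S$, $m$, the rank of $\E$ and the variant, such that
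\[
[A^\circ]\,\LL^{-\chi(\E)}=\mathfrak e_\Sigma+O(\LL^{-m})
\]
whenever $\E$ is $m$-positive.
\end{lemma}

\begin{proof}
The set $A$ is an affine space of dimension $\chi(\E)$. It maps onto the space of first-order jets along any reduced divisor of degree at most $m$ disjoint from $S$. In a local frame adapted to $\E\to\mathscr L$, the bad jets at $v$ form a fixed variety, of codimension $1$ if $v\in\Sigma$ and $2$ otherwise. Hence the sections with at least $m$ bad points have codimension at least $m$.

For $i\geqslant0$, let $Z_i$ parametrise a section $\sigma\in A$ together with a chain $\varnothing\neq D_1\subsetneq\dots\subsetneq D_i$ of sets of bad points, each of cardinality less than $m$. The map $Z_i\to A$ has finite fibres. Over the sections with between $1$ and $m-1$ bad points, adding or removing the set of all bad points is an involution on chains which changes the parity of $i$. Therefore
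\[
[A^\circ]=\sum_i(-1)^i[Z_i]+O(\LL^{\chi(\E)-m}).
\]
Now fix a chain. The corresponding sections form an affine bundle over the product of the Weil restrictions, along $D_i$, of the varieties of bad jets. So $[Z_i]\LL^{-\chi(\E)}$ is the fibre at $\Sigma$ of a class depending only on the data listed. This class is $1$ for $i=0$ and $O(\LL^{-1})$ for $i>0$.
\end{proof}

\subsection{Motivic Euler products}
We only need Euler products with constant coefficients over an open subset $\C^\circ$ of $\C$; see \cite{GLM04}, \cite[Chap.~3]{Bil23} and \cite[\S6]{BH21}. Let
\[
P=1+\sum_{\nn\neq0}p_\nn\TT^\nn
\]
be a series in finitely many variables over $\M_k$. The coefficient $Q_\nn$ of $\TT^\nn$ in $\prod_{v\in\C^\circ}P$ is a class over $\Sym^\nn\C^\circ=\prod_i\Sym^{n_i}\C^\circ$. We use the following properties.

\begin{enumerate}
\item[(E1)] If $p_\nn=[I_\nn]\LL^{-a_\nn}$, the fibre of the product above a $K$-point $\sum_v\nn_vv$ is
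\[
\prod_v\big[\mathrm{Res}_{\kappa(v)/K}I_{\nn_v}\big]\,\LL^{-a_{\nn_v}\deg v}.
\]
\item[(E2)] The product is multiplicative in $P$, its coefficients being multiplied through addition of divisors.
\item[(E3)] If $p_\nn=O(\LL^{-1-\varepsilon|\nn|})$ for all $\nn\neq0$, then $Q_\nn$ is a combination of classes $[Z]\LL^{-i}$ with $\dim_kZ-i\leqslant-\varepsilon|\nn|$. The sum of the $Q_\nn$ in $\widehat{\M_k}$ depends only on $P(\mathbf 1)$, and is written $\prod_{v\in\C^\circ}P(\mathbf 1)$.
\end{enumerate}

The estimate in (E3) holds because $\Sym^i$ sends $O(\LL^e)$ to $O(\LL^{ie})$. For the last assertion, put $\mathrm{Exp}=\sum_i\Sym^i$, write $P=\prod_\nn\mathrm{Exp}(q_\nn\TT^\nn)$, and let $q=\sum q_\nn$. Then $P(\mathbf 1)=\mathrm{Exp}(q)$ determines $q$, and the sum in question is $\mathrm{Exp}([\C^\circ]q)$.

\section{Group compactifications and the motivic kernel}\label{sec:geometry}

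\subsection{Arcs and boundary cocharacters}
We normalise the motivic volume of arcs by $\vol X(k[[t]])=[X]\LL^{-n}$. We freely use the change of variables formula for motivic integrals \cite{CL08,CLNS18}. If $D$ is a reduced divisor contained in $X\setminus\Omega$, then
\begin{equation}\label{eq:contact}
\vol\{\ord_D\geqslant i\}=O(\LL^{-\varepsilon i}),\qquad \vol\{\ord_D\geqslant2\}=O(\LL^{-2}).
\end{equation}
The first estimate is the positivity of the log canonical threshold \cite{Mus02}. The second holds because the singular locus of $D$ has codimension at least two in $X$.

Let $(D_j)_{j\in J}$ be the geometric components of $X\setminus G$, and let $-\sum\kappa_jD_j$ be the divisor of an invariant volume form on $G$. Since $\Pic(G)$ is finite, the $D_j$ span $\Pic(X)_{\mathbf Q}$.

At a geometric place, $G(F_v)$ is the disjoint union of the double cosets $\KK_vt^\mu\KK_v$, with $\mu$ a dominant cocharacter. Elements of this double coset are said to have \emph{type} $\mu$. Viewed as arcs in $X$, they all have the same contact order $e_j(\mu)$ with $D_j$. We put $|e(\mu)|=\sum_je_j(\mu)$.

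The variety $\Gr^\mu_v=\KK_vt^\mu\KK_v/\KK_v$ is irreducible of dimension $\langle2\rho,\mu\rangle$, where $2\rho$ is the sum of the positive roots. If $N$ is the group generated by the root subgroups $U_\alpha$ with $\langle\alpha,\mu\rangle>0$, then $N(\OO_v)t^\mu\KK_v/\KK_v$ is dense and open in $\Gr_v^\mu$. For $\mu\neq0$ we set
\[
\cod(\mu)=\sum_j\kappa_je_j(\mu)-\langle2\rho,\mu\rangle-1 .
\]

The closure $\overline T$ of $T$ in $X$ is a connected component of the fixed locus of $T$ acting by conjugation. It is therefore a smooth projective toric variety, whose fan is stable under the Weyl group.

\begin{lemma}\label{lem:boundary}
For each $j$ there is a dominant cocharacter $\lambda_j$ with $e_j(\lambda_j)=|e(\lambda_j)|=1$ and $\cod(\lambda_j)=0$. There is $\varepsilon_0\in(0,1]$ such that $\cod(\mu)\geqslant\varepsilon_0|e(\mu)|$ for every other non-zero dominant $\mu$. The $\lambda_j$ are exactly the dominant primitive generators of rays of the fan of $\overline T$.
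\end{lemma}

\begin{proof}
We work over $\bar k$. The functions $e_j$ are linear on each cone of the fan, and $|e|\geqslant1$ on the generators. So only finitely many $\mu$ have a given value of $|e(\mu)|$.

By change of variables, the arcs of type $\mu$ have volume $[\Gr^\mu][G]\LL^{-n-\sum\kappa_je_j(\mu)}$. This class has dimension $-1-\cod(\mu)$. If $|e(\mu)|\geqslant2$, then \eqref{eq:contact} gives $\cod(\mu)\geqslant\max(1,\varepsilon|e(\mu)|-1)$.

The arcs with $e_j=|e|=1$ form an irreducible cylinder of codimension one, which is a finite union of double cosets. Comparing Poincar\'e polynomials, exactly one of these has $\cod=0$, and the others have $\cod\geqslant1$. This proves the first two assertions.

Since $|e(\lambda_j)|=1$, each $\lambda_j$ is the primitive generator of a ray. By \cite[Proposition 8]{Tim03}, the $G\times G$-orbits of $X$ correspond, compatibly with closures, to the Weyl orbits of faces of the polytope of $\overline T$. So the number of boundary divisors equals the number of dominant rays.
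\end{proof}

The $k$-point $\lim_{t\to0}t^{\lambda_j}$ lies on $D_j$ and on no other boundary component. Hence $D_j$ is defined over $k$.

\subsection{Small cocharacters}
The smoothness of $X$ forces some of the $\lambda_j$ to be small.

\begin{lemma}\label{lem:small}
Let $\theta$ be the highest root of an irreducible component of the root system. There is $j\in J$ such that $\lambda=\lambda_j$ satisfies one of the following.
\begin{enumerate}
\item[(a)] $\langle\theta,\lambda\rangle=1$, and $\langle\alpha,\lambda\rangle\leqslant1$ for all roots $\alpha$.
\item[(b)] $\langle\theta,\lambda\rangle=2$, $\langle\alpha,\lambda\rangle\leqslant1$ for all other roots $\alpha$, and $\theta$ is a sum of two long roots.
\item[(c)] $G=\Sp(V)\times G'$, the root $\theta$ belongs to $\Sp(V)$, and $\lambda=\theta^\vee+\zeta$ with $\zeta$ central.
\end{enumerate}
\end{lemma}

\begin{proof}
We first choose a cocharacter $\mu$. Suppose that the component has type $C_\ell$, with $\ell\geqslant1$, and that $\theta\notin2\mathcal X^*(T)$. Then $\theta$ is odd on some cocharacter and even on all coroots. The minimal dominant element $\mu$ in the class of that cocharacter modulo coroots is minuscule, and $\langle\theta,\mu\rangle=1$. In all other cases take $\mu=\theta^\vee$, so that $|\langle\alpha,\mu\rangle|\leqslant1$ for $\alpha\neq\pm\theta$.

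Let $\sigma$ be the cone of the fan whose relative interior contains $\mu$. Then $\mu$ is a combination of the generators of $\sigma$ with positive integral coefficients. We claim that
\[
|\langle\alpha,\varrho\rangle|\leqslant\max(1,|\langle\alpha,\mu\rangle|)
\]
for every generator $\varrho$ and every root $\alpha$. This is clear if $\alpha$ has constant sign on $\sigma$. Otherwise the reflection $s_\alpha$ fixes a point of the relative interior of $\sigma$, so it permutes the generators. Then $\varrho-s_\alpha\varrho=\langle\alpha,\varrho\rangle\alpha^\vee$ is zero or primitive, and $|\langle\alpha,\varrho\rangle|\leqslant1$.

Choose $\varrho$ with $\langle\theta,\varrho\rangle>0$, and let $\lambda$ be its dominant conjugate. If $\langle\theta,\varrho\rangle=1$ we are in case (a). Otherwise $\mu=\theta^\vee$ and $\langle\theta,\varrho\rangle=2$. Outside type $C$, the highest root is a sum of two long roots, and we are in case (b).

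There remains type $C_\ell$ with $\theta\in2\mathcal X^*(T)$. The halves of the positive long roots are then characters, dual to a basis of the coroot lattice of the component. So the root datum splits off that of $\Sp_{2\ell}$. As $\theta$ takes only even values, it has constant sign on $\sigma$, and $\varrho$ is the only generator on which it is non-zero. Every reflection fixing $\theta^\vee$ therefore fixes $\varrho$. The roots of these reflections, together with $\theta$, span the space generated by all roots. Hence $\varrho-\theta^\vee$ is central.
\end{proof}

\subsection{The motivic kernel}
Fix $\Sc$, $W$ and $\delta$. Put $\delta_j=\delta\cdot D_j$ and
\[
\Delta=\delta\cdot\omega_X^{-1}=\sum_j\kappa_j\delta_j .
\]
Fix also a faithful representation of $G$. An element $x\in G(\A)$ has \emph{complexity at most $h$} if the poles of $x$ and $x^{-1}$ are bounded by an effective divisor of degree at most $h$. We always assume $h\geqslant s+1$.

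\begin{definition}
For $x,y\in G(\A)$ and $\gamma\in G(F)$, let $\mu_v$ be the type of $\gamma_v=x_v^{-1}\gamma y_v$. We denote by $\N(x,y)$ the set of $\gamma$ such that $\sum_ve_j(\mu_v)=\delta_j$ for all $j$, and such that the arcs $\gamma_v$ restrict on $\Sc$ to a point of $W$. The \emph{motivic kernel} is
\[
f(x,y)=[\N(x,y)]\,\LL^{-\Delta}\in\M_K .
\]
\end{definition}

The matrix entries of $\gamma\in\N(x,y)$ have bounded degree, and the conditions involve jets of bounded order. So $\N(x,y)$ is constructible, also when $x$ and $y$ vary in algebraic families. We have $\N(1,1)=\Hom^\delta(\C,X\mid W)_G$, and
\begin{equation}\label{eq:automorphy}
f(\gamma_0x\kappa,y)=f(x,y)\qquad\text{for }\gamma_0\in G(F),\ \kappa\in\KK^\Sc .
\end{equation}

Let $x$ and $y$ have complexity at most $h$. We call the family $(\gamma_v\KK_v)_v$ the \emph{modification} attached to $\gamma$. It determines $\gamma$ up to the group $G(F)\cap y\KK y^{-1}$, which has dimension $O(h)$. Only finitely many lists of non-zero types $(\mu_v)$ occur. The modifications with a given list, the places being free to move, form a variety of dimension
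\begin{equation}\label{eq:modifications}
\sum_v\big(1+\langle2\rho,\mu_v\rangle\big)=\Delta-\sum_v\cod(\mu_v).
\end{equation}
In particular
\begin{equation}\label{eq:trivial}
\dim\N(x,y)\leqslant\Delta+O(h).
\end{equation}

\begin{lemma}\label{lem:dimension}
Suppose that $x_v=y_v=1$ outside a set $S$ of degree $O(h)$, and fix $j$. Let $B_{\xi,v}\subset\Gr_v^{\lambda_j}$ be a constructible family of subsets, indexed by $v\in\C\setminus S$ and by the points $\xi$ of a variety $\Xi$. Assume that, for each $\xi$, the set $B_{\xi,v}$ is dense for at most $e$ places $v$.

Consider the $\gamma\in\N(x,y)$ such that, for some $\xi$, at most $\delta_j/2$ places $v\notin S$ satisfy $\gamma\KK_v\in\Gr_v^{\lambda_j}\setminus B_{\xi,v}$. They form a set of dimension at most
\[
\Delta-\varepsilon_0\delta_j/2+\dim\Xi+e+O(h).
\]
\end{lemma}

\begin{proof}
Fix $\xi$, the list of types, and the number $i$ of places $v\notin S$ with $\gamma\KK_v\in B_{\xi,v}$. The corresponding modifications have dimension at most $\Delta-\sum\cod(\mu_v)-i+e$. By Lemma \ref{lem:boundary}, the places of type other than $\lambda_j$ contribute at most $\varepsilon_0^{-1}\sum\cod(\mu_v)$ to $\delta_j$. Therefore
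\[
i+\varepsilon_0^{-1}\sum_v\cod(\mu_v)\geqslant\delta_j/2-\deg S ,
\]
which gives the bound.
\end{proof}

\section{Unipotent harmonic analysis}\label{sec:invariance}

We write $\mathfrak a\approx\mathfrak a'$ for $\mathfrak a-\mathfrak a'=O(\LL^{-\varepsilon d(\delta)+ch})$. The constants do not depend on $K$, $\Sc$ or $W$. By Lemma \ref{lem:pointwise}, such relations may be summed over varieties of dimension $O(h)$.

\begin{theorem}\label{thm:invariance}
Let $x,y\in G(\A)$ and $u\in U(\A)\cup U^-(\A)$ have complexity at most $h$. Then
\[
f(ux,y)\approx f(x,y)\approx f(x,uy).
\]
\end{theorem}

Until \S\ref{ssec:end}, we fix $\theta$ and $\lambda=\lambda_j$ as in Lemma \ref{lem:small}. We put $m=\lfloor\varepsilon_1\delta_j\rfloor$, where $\varepsilon_1$ is a sufficiently small constant. By \eqref{eq:trivial} we may assume $m\geqslant1$.

Given $x,y,u$, we choose a non-empty set $S$ of places, of degree $O(h)$, which contains the support of $\Sc$ and outside which $x,y,u$ lie in $\KK_v$. By \eqref{eq:automorphy} we may replace their components outside $S$ by $1$. We shall also choose effective divisors $S_1\leqslant S_2$, with support $S$ and degree $O(h)$. Their ideals in $\OO_S$ are denoted by $\fm_1\supset\fm_2$.

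\subsection{Means}
Let $A\simeq\mathbf G_a^l$ be a vector subgroup of $G_F$. By \eqref{eq:automorphy}, for $S_1$ large the function $a\mapsto f(ax,y)$ on $A(\A)$ factors through the vector space $E=H^1(\C,\OO(-S_1))^l$. A linear section of $A(\A)\to E$ turns it into a class over $E$.

Its \emph{mean} is its sum over $E$ divided by $\LL^{\dim E}$. The mean can be computed on any vector space mapping linearly onto $E$. In particular it does not depend on $S_1$.

\subsection{Moving the poles}
Suppose that we are in case (a) or (b). Let $\fn_i$ be the weight $i$ subspace of $\mathrm{Lie}(G)$ for $\lambda$, and let $N=\exp(\fn_1\oplus\fn_2)$. The central subgroup $N_2=\exp\fn_2$ of $N$ is trivial in case (a) and equal to $U_\theta$ in case (b). Let $\bar f(x,y)$ be the mean of $f(ax,y)$ over $a\in N_2(\A)$.

\begin{proposition}\label{prop:poles}
For $u\in N(\A)$ of complexity at most $h$, we have $\bar f(ux,y)\approx\bar f(x,y)$.
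\end{proposition}

\begin{proof}
Write elements of $R=N\lambda(\Gm)$ as $\phi=\exp(\nu_1+\nu_2)\lambda(z)$, with $\nu_i\in\fn_i$. For $p\in N$, let $p_1$ be the $\fn_1$-component of $\log p$. Define two subgroups of $R(F_S)$:
\[
R^0=\exp\big((\fn_1\oplus\fn_2)\otimes\fm_1\big)\,\lambda(1+\fm_2),\qquad
R^1=\exp(\fn_2\otimes\fm_1^{-1})\,R^0 .
\]
We choose $S_1,S_2$ so that $\deg S_1>2g-2$, $x^{-1}R^0x\subset\KK^\Sc$ and $\fm_2u_1\subset\fn_1\otimes\fm_1$. Put
\begin{align*}
Y_1&=\{(\gamma,\eta):\eta\in R^1/R^0,\ \gamma\in\N(\eta x,y)\},\\
Y_2&=\{(\gamma,\eta):\eta\in uR^1/R^0,\ \gamma\in\N(\eta x,y)\}.
\end{align*}
The space $\fm_1^{-1}/\fm_1$ maps onto $H^1(\OO(-S_1))$. So $[Y_1]$ and $[Y_2]$ are equal to $\bar f(x,y)$ and $\bar f(ux,y)$, multiplied by the same factor $\LL^{\Delta+O(h)}$.

\smallskip
\emph{Step 1: the moves.}
A place $v\notin S$ is \emph{trivial} for $\gamma$ if $\gamma\in\KK_v$. It is \emph{mobile} if $\gamma\in N(\OO_v)t^\lambda\KK_v$, and \emph{frozen} otherwise. All three conditions are stable under left multiplication by $R(\OO_v)$. Let $M(\gamma)$ and $\Sigma(\gamma)$ be the reduced divisors of mobile and frozen places.

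Call $\phi\in R(F)$ a \emph{move} for a point $(\gamma,\eta)$ of $Y_1$, respectively $Y_2$, if:
\begin{itemize}
\item at $S$, it lies in $uR^1$, respectively $R^1u^{-1}$;
\item at each frozen place, it lies in $R(\OO_v)$;
\item every other place is trivial or mobile for $\phi\gamma$.
\end{itemize}

At a place $v\notin S$ which is not frozen, write $\gamma\in p_vt^{i_v\lambda}\KK_v$, with $p_v\in N(\OO_v)$ and $i_v\in\{0,1\}$. Then
\[
\phi\gamma\in\exp(\nu_1+\nu_2)\,\lambda(z)p_v\lambda(z)^{-1}\,t^{(i_v+\ord_vz)\lambda}\,\KK_v .
\]
By the Iwasawa decomposition, the third condition means that
\begin{equation}\label{eq:local}
i_v+\ord_vz\in\{0,1\}\quad\text{and}\quad\exp(\nu_1+\nu_2)\,\lambda(z)p_v\lambda(z)^{-1}\in N(\OO_v).
\end{equation}
Thus $\Sigma(\phi\gamma)=\Sigma(\gamma)$, the types at the frozen places are unchanged, and $M(\phi\gamma)=M(\gamma)+\divv z$. So the multidegree is preserved. It follows that $(\phi\gamma,\phi\eta)$ is a point of the other set $Y_i$, for which $\phi^{-1}$ is a move.

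Let $Z$ be the set of points of $Y_1$ equipped with a move. It maps to $Y_1$ and to $Y_2$, and the fibres of both maps are the sets of moves.

\smallskip
\emph{Step 2: counting the moves.}
At frozen places put $i_v=0$ and $p_v=1$. Let $\E(\gamma)$ be the vector bundle with generic fibre $\fn_1(F)\oplus F$ defined by the lattices
\[
\{(\nu_1,z):\ord_vz\geqslant-i_v,\ \nu_1+zp_{v,1}\in\fn_1(\OO_v)\}\qquad(v\notin S)
\]
and by $(\fn_1\otimes\fm_1)\oplus\fm_2$ at $S$. These lattices depend only on $\gamma$, so $\E(\gamma)$ is defined over the field of definition of $\gamma$. The coordinate $z$ maps $\E(\gamma)$ onto $\OO(M-S_2)$, with kernel $\fn_1\otimes\OO(-S_1)$. In particular $\chi(\E(\gamma))$ depends only on $\deg M$.

By \eqref{eq:local}, the conditions on $(\nu_1,z)$ define exactly the set $A^\circ$ of Lemma \ref{lem:sieve}, for the coset of $(\pm u_1,1)$ at $S$. Given $(\nu_1,z)$, the element $\nu_2$ must lie in a prescribed coset of $\fn_2(\OO_v)$ for each $v\notin S$, and of $\fn_2\otimes\fm_1^{-1}$ at $S$. Since $H^1(\OO(S_1))=0$, it ranges over an affine space of constant dimension.

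The group law of $R/N_2$ is $(\nu_1,z)(\nu_1',z')=(\nu_1+z\nu_1',zz')$. Right multiplication by a move $\phi$ is therefore linear, and it carries the lattices of $\E(\phi\gamma)$ onto those of $\E(\gamma)$. So moves preserve the subsets $Y_i^+\subset Y_i$ on which $\E(\gamma)$ is $m$-positive. We apply Lemmas \ref{lem:sieve} and \ref{lem:transport}, with $B$ the space of pairs $(\Sigma,\deg M)$, and get
\[
[Y_1^+]-[Y_2^+]=O(\LL^{\Delta-m+O(h)}).
\]

\emph{Step 3: positivity.}
If $\E(\gamma)$ is not $m$-positive, Serre duality gives a non-zero map
\[
\E(\gamma)\to\omega(D),\qquad(\nu_1,z)\mapsto\xi(\nu_1)+\beta z,
\]
with $D$ effective of degree at most $2m$. The bundle $\E(\gamma)$ contains $(\fn_1\otimes\OO(-S_1))\oplus\OO(-S_2)$. Hence
\[
\xi\in\fn_1^\vee\otimes H^0(\omega(D+S_1)),\qquad\beta\in H^0(\omega(D+S_2)).
\]
The triples $(D,\xi,\beta)$ form a variety of dimension $O(m+h)$ which does not depend on $\gamma$.

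At a mobile place $v\notin D$, the lattice contains $(-p_{v,1}/t,1/t)$, so that
\[
\beta(v)=\xi(v)\big(p_{v,1}(v)\big).
\]
This is a nowhere dense condition on $\gamma\KK_v$, except at the $O(m+h)$ common zeros of $\xi$ and $\beta$. For a place of type $\lambda$, being frozen is also a nowhere dense condition. By Lemma \ref{lem:dimension},
\[
\dim(Y_i\setminus Y_i^+)\leqslant\Delta-\varepsilon_0\delta_j/2+O(m+h).
\]
For $\varepsilon_1$ small enough, this proves the proposition.
\end{proof}

\subsection{Root exchange}

\begin{proposition}\label{prop:exchange}
In cases (a) and (b), $f(ux,y)\approx f(x,y)$ for $u\in U_\theta(\A)$ of complexity at most $h$.
\end{proposition}

\begin{proof}
Case (a) is contained in Proposition \ref{prop:poles}. In case (b), write $\theta=\beta+\beta'$ with $\beta,\beta'$ long. Then $A=U_\theta U_\beta\simeq\mathbf G_a^2$ is a subgroup of $N$. It is normalised by the group $\mathrm{SL}_2$ attached to $\beta'$, which acts on it by the standard representation.

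Consider $\varphi(a)=f(ax,y)$ as a class over $E=H^1(\OO(-S_1))^2$. We may arrange that $e=\dim E$ is positive and $O(h)$, and that all points of $E$ have lifts of complexity $O(h)$. Let $\bar\varphi$ be the mean of $\varphi$.

We claim that the mean of $\varphi$ over any hyperplane $H\subset E$, defined over any extension of $K$, is $\approx\bar\varphi$. By Serre duality, $H$ is the kernel of a non-zero pair $(\xi_1,\xi_2)\in H^0(\omega(S_1))^2$. Let $A'\subset A_F$ be the line $\xi_1a_1+\xi_2a_2=0$. The image $E'$ of $A'(\A)$ in $E$ is contained in $H$.

There is $\gamma_0\in\mathrm{SL}_2(F)$, of complexity $O(h)$, such that $\gamma_0A'\gamma_0^{-1}=U_\theta$. By \eqref{eq:automorphy}, the mean of $\varphi$ over a coset $a+E'$ equals
\[
\bar f(\gamma_0ax,y)=\bar f\big((\gamma_0a\gamma_0^{-1})\gamma_0x,y\big)\approx\bar f(\gamma_0x,y).
\]
The last step is Proposition \ref{prop:poles}, as $\gamma_0a\gamma_0^{-1}\in N(\A)$. The right-hand side is independent of $a$. Averaging over $a\in H$ and over $a\in E$ proves the claim.

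Now sum over all hyperplanes:
\[
\sum_{H\in\PP^{e-1}}\ \sum_{a\in H}\varphi(a)=\LL^{e-1}\varphi(0)+[\PP^{e-2}]\,\LL^e\,\bar\varphi .
\]
By the claim, the left-hand side is $\approx[\PP^{e-1}]\LL^{e-1}\bar\varphi$. Since $[\PP^{e-1}]-\LL[\PP^{e-2}]=1$, we obtain $f(x,y)=\varphi(0)\approx\bar\varphi$. Replacing $x$ by $ux$ translates $\varphi$ and does not change its mean.
\end{proof}

\subsection{Symplectic factors}

\begin{proposition}\label{prop:symplectic}
In case (c), $f(ux,y)\approx f(x,y)$ for $u\in U_\theta(\A)$ of complexity at most $h$.
\end{proposition}

\begin{proof}
Let $\dim V=2\ell$, and let $u_w(z)=1+z\langle w,\cdot\rangle w$ denote a transvection. We have $u=u_{w_0}(z_0)$, with $w_0\in V$ a highest weight vector and $z_0\in F_S$.

If $\gamma$ has type $\lambda$ at $v$, its symplectic component has a simple pole with residue of rank one. Let $l_v\subset V$ be the image of this residue. The resulting map $\Gr^\lambda_v\to\PP(V)$ has one-dimensional fibres, which are affine lines. If $w(v)\neq0$, the cosets $u_w(z)t^\zeta\KK_v$, where $z$ has a simple pole, form a dense subset of the fibre above the line of $w(v)$. They are parametrised by the residue of $z$.

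Let $P(\gamma)$ be the reduced divisor of places $v\notin S$ of type $\lambda$. By Lemma \ref{lem:dimension}, we may discard the $\gamma$ with $\deg P\leqslant\delta_j/2$. So we fix $d>\delta_j/2$, and compare the subsets $\N_1\subset\N(x,y)$ and $\N_2\subset\N(ux,y)$ on which $\deg P=d$.

Put $a'=\lfloor d/(4\ell+2)\rfloor$ and $a=d-a'$. Choose a line bundle $\mathscr A$ of degree $a$, trivialised over $\OO_S$. Choose $S_1,S_2$ so that $\fm_2z_0\subset\fm_1$ and
\[
u_w(p/q)\,\zeta(q)\in u\,x\KK^\Sc x^{-1}\quad\text{at }S
\]
whenever $w\equiv w_0$ and $q\equiv1$ modulo $\fm_2$, and $p\equiv z_0$ modulo $\fm_1$.

Let $Y_i$ be the set of pairs $(\gamma,w)$, with $\gamma\in\N_i$ and $w\in V\otimes H^0(\mathscr A)$, such that $w\equiv w_0$ modulo $\fm_2$ and $w(v)\in l_v$ for all $v\in P$. Let $\mathscr V(\gamma)\subset V\otimes\mathscr A(-S_2)$ be the subsheaf defined by the conditions along $P$. Its Euler characteristic
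\[
\chi_0=2\ell a-(2\ell-1)d+O(h)
\]
does not depend on $\gamma$. If $H^1(\mathscr V(\gamma))=0$, the fibre of $Y_i$ above $\gamma$ is an affine space of dimension $\chi_0$.

\smallskip
\emph{Step 1: the moves.}
Given $(\gamma,w)$, a place $v\notin S$ is \emph{trivial} if $w(v)\neq0$ and $\gamma\in\KK_v$. It is \emph{mobile} if $w(v)\neq0$ and $\gamma\in u_w(z_v)t^\zeta\KK_v$, for a local section $z_v$ of $\mathscr A^{-2}$ with a simple pole. It is \emph{frozen} otherwise. Let $M\leqslant P$ and $\Sigma$ be the divisors of mobile and frozen places. Put $i_v=1$ at mobile places, and $i_v=0$, $z_v=0$ at the others.

A \emph{move} is a pair $(p,q)$, with $p$ a rational section of $\mathscr A^{-2}$ and $q\in F^\times$, such that:
\begin{itemize}
\item at $S$, $q\in1+\fm_2$ and $p\in\pm z_0+\fm_1$, with sign $+$ on $Y_1$ and $-$ on $Y_2$;
\item at each frozen place, $q$ is a unit and $p$ is regular;
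\item at every other place, $i_v+\ord_vq$ is $0$ or $1$, and it is the pole order of $z_v+p/q$.
\end{itemize}
A move replaces $\gamma$ by $u_w(p/q)\zeta(q)\gamma$ and keeps $w$. It preserves $\Sigma$ and the types along $\Sigma$, and it replaces $M$ by $M+\divv q$. Since $u_w$ fixes $w$, it preserves the conditions $w(v)\in l_v$. So moves exchange $Y_1$ and $Y_2$. The inverse of $(p,q)$ is the move $(-p/q^2,1/q)$.

Let $\E(\gamma,w)$ be the rank two bundle defined by the lattices
\[
\{(p,q):\ord_vq\geqslant-i_v,\ \ord_v(p+qz_v)\geqslant-i_v\}\qquad(v\notin S)
\]
and by $\fm_1\oplus\fm_2$ at $S$. It is an extension of $\OO(M-S_2)$ by $\mathscr A^{-2}(M-S_1)$. The moves form the set $A^\circ$ of the strict variant of Lemma \ref{lem:sieve}.

Moves compose by the bilinear law $(p,q)(p',q')=(pq'+qp',qq')$. Multiplication by a move therefore identifies the bundles $\E$ attached to its two ends. Let $Y_i^+$ be the locus where $\E$ is $m$-positive. Lemmas \ref{lem:sieve} and \ref{lem:transport} give
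\begin{equation}\label{eq:symp}
[Y_1^+]-[Y_2^+]=O\big(\LL^{\max_i\dim Y_i-m}\big).
\end{equation}

\emph{Step 2: the dimension of $Y_i$.}
By \eqref{eq:modifications}, the part of the modification away from $P$ depends on at most $\Delta_0=\Delta-(2\ell+1)d$ parameters. Note that
\[
\Delta+\chi_0=\Delta_0+2d+2\ell a+O(h).
\]
Suppose that $w$ vanishes at $e$ points of $P$, and that $\deg M=d'$. The divisor $P$ depends on $d$ parameters, and $w$ on at most $2\ell(a-e+1)$. The cosets $\gamma\KK_v$ for $v\in P$ then depend on at most $2\ell e+d'$ parameters. So these pairs have dimension at most
\begin{equation}\label{eq:pairs}
\Delta+\chi_0-(d-d')+O(h).
\end{equation}

\emph{Step 3: positivity of $\E$.}
If $\E$ is not $m$-positive, there is a non-zero map $(p,q)\mapsto\xi p+\beta q$ from $\E$ to $\omega(D)$, with $\deg D\leqslant2m$. Here
\[
\xi\in H^0\big(\mathscr A^2\otimes\omega(D+S_1-M)\big),\qquad\beta\in H^0(\omega(D+S_2)),
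\]
and $\beta-\xi z_v$ vanishes at every $v\in M\setminus D$. If $\xi=0$, this forces $d'=O(m+h)$.

Suppose $\xi\neq0$, and let $e'$ be the number of points of $M$ at which it vanishes as a section of the displayed bundle. Given $M$, the triple $(D,\xi,\beta)$ depends on at most $2a-d'-e'+O(m+h)$ parameters. It determines the residue of $z_v$ at no fewer than $d'-e'-2m$ mobile places. The bound \eqref{eq:pairs} may thus be replaced by
\[
\Delta+\chi_0+(d-d')-2a'+O(m+h).
\]
Taking the better of the two bounds, we find in all cases that
\[
\dim(Y_i\setminus Y_i^+)\leqslant\Delta+\chi_0-a'+O(m+h).
\]

\emph{Step 4: vanishing of $H^1(\mathscr V)$.}
If $H^1(\mathscr V(\gamma))\neq0$, there is a non-zero
\[
\eta\in V^\vee\otimes H^0\big(\mathscr A^{-1}\otimes\omega(P+S_2)\big)
\]
such that $\eta(v)$ vanishes on $l_v$ for every $v\in P$. Given $P$, this section depends on at most $2\ell a'+O(h)$ parameters, and it has at most $a'+O(h)$ zeros. At every other point of $P$ it imposes one condition on $l_v$. Since $d-(2\ell+1)a'\geqslant d/2$, these $\gamma$ form a set of dimension at most $\Delta-d/2+O(h)$.

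For a pair $(\gamma,w)$ above such a $\gamma$, we have $\eta(w)\in H^0(\omega(S_2))$. The section $w$ is determined by $\eta(w)$ and by $2\ell-1$ of its coordinates. In the count of Step 2, it therefore depends on at most $(2\ell-1)(a-e)+O(h)$ parameters. As $d'\leqslant d-e$, these pairs have dimension at most
\[
\Delta_0+2d+2\ell a'+(2\ell-1)a+O(h)\leqslant\Delta+\chi_0-d/2+O(h).
\]

Step 4 shows that $[\N_i]\LL^{-\Delta}\approx[Y_i]\LL^{-\Delta-\chi_0}$. For $\varepsilon_1$ small enough, Step 3 allows us to replace $Y_i$ by $Y_i^+$. We conclude by \eqref{eq:symp} and \eqref{eq:pairs}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:invariance}}\label{ssec:end}
We know that $f(ux,y)\approx f(x,y)$ for $u\in U_\theta(\A)$, for each highest root $\theta$. By \eqref{eq:automorphy}, the same holds for every $G(k)$-conjugate of $U_\theta$. This includes all long root subgroups.

Let $\alpha$ be a short root. Write $\alpha=\beta+\alpha'$, with $\beta$ long and $\alpha'$ short, in a subsystem of type $B_2$ or $G_2$. Let $\mathfrak g'$ be the sum of the root spaces in the string $\beta,\beta+\alpha',\dots$ By the Vandermonde determinant, $\mathfrak g'$ is spanned by at most four $U_{\alpha'}(k)$-conjugates of a root vector for $\beta$.

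In type $B_2$ the space $\mathfrak g'$ is commutative. In type $G_2$ its brackets lie in the long root space of $2\beta+3\alpha'$, which centralises it. Hence the element of $U_\alpha$ with coordinate $z$ is a product of at most five elements of $G(k)$-conjugates of $U_\theta$, whose coordinates are constant multiples of $z$ or $z^2$.

Every $u$ as in the theorem is thus a product of $O(1)$ elements of complexity $O(h)$ for which the first relation is known. The second relation follows from the first by $\gamma\mapsto\gamma^{-1}$, which replaces $X$ by the same variety with the two factors of $G\times G$ exchanged. \qed

\section{The motivic Poisson formula}\label{sec:poisson}

\subsection{Unipotent orbital integrals}
The group $H=U\times U^-$ acts on $X$ by $(u,u')\cdot p=upu'^{-1}$, and this action identifies $H\times T$ with $\Omega$. Since $\Pic(\Omega)=0$, we have an exact sequence of free $\ZZ$-modules
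\begin{equation}\label{eq:exact}
0\longrightarrow\Pic(X)^\vee\longrightarrow\ZZ^\D\overset{\pi}{\longrightarrow}\mathcal X_*(T)\longrightarrow0 .
\end{equation}
Here $\pi$ sends the vector of contact orders of an arc in $\Omega(F_v)$ to the valuation of its $T$-component. We identify $\delta$ with its image in $\ZZ^\D$.

Let $H^0\subset\prod_vH(\OO_v)$ be the kernel of restriction to $\Sc$. Let $\mathscr Z$ be the set of pairs
\[
(\tau,H^0\eta)\in T(F)\times H^0\backslash H(\A)
\]
such that the adelic point $\eta\cdot\tau$ satisfies $W$ and has total contact order $\delta_j$ with each $D_j$.

By the product formula, the vector of total contact orders of $\eta\cdot\tau$ with all $D\in\D$ lies in $\ker\pi$. It agrees with $\delta$ on the $D_j$, so it equals $\delta$. This bounds the degree of $\tau$ and the poles of $\eta$. Hence $\mathscr Z$ is a constructible set, with coordinates given by $\tau$, the polar parts of $\eta$ and its jets along $\Sc$.

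\begin{definition}
We give $\prod_vH(\OO_v)$ volume one, and accordingly set
\[
\sum_{\tau\in T(F)}\int_{H(\A)}\Phi_\delta(\eta\cdot\tau)\,\mathrm d\eta=\LL^{-(n-r)s}[\mathscr Z].
\]
\end{definition}

\subsection{The small Bruhat cells}

\begin{lemma}\label{lem:cells}
If $(x,y)\in H(\A)$ has complexity $O(1)$, then $\N(x,y)\setminus\Omega(F)$ has dimension at most $\Delta-\varepsilon d(\delta)+O(1)$.
\end{lemma}

\begin{proof}
Choose a reduced divisor $\Sc'$ on $\C$ of degree $i=\varepsilon_2d(\delta)+O(1)$, with $\varepsilon_2$ small. Let $W'$ be the set of maps $\Sc'\to X$ sending at least $i/2$ geometric points into $G\setminus\Omega$. We denote by $\N'$ and $f'$ the objects obtained by using $(\Sc',W')$ in place of $(\Sc,W)$.

For every $p\in G$, the set of $u\in U^-$ with $u^{-1}p\in\Omega$ is dense. Indeed, the closure of every $U^-$-orbit in $G/TU^-$ contains the base point. Let $u$ range over $\Hom(\Sc',U^-)$, lifted to $U^-(\OO_{\Sc'})$. For a given $\gamma$, the $u$ such that $\gamma\in\N'(u,1)$ have codimension at least $i/2$. By \eqref{eq:trivial}, applied without jet conditions, the average of $f'(u,1)$ over $u$ is $O(\LL^{-i/2+O(1)})$.

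We now use Theorem \ref{thm:invariance} with $h=i+O(1)$. It shows that $f'(x,y)$ and every $f'(u,1)$ differ from $f'(1,1)$ by $O(\LL^{-\varepsilon d(\delta)+O(i+1)})$. For $\varepsilon_2$ small, it follows that
\[
\dim\N'(x,y)\leqslant\Delta-i/2+O(1).
\]

If $\gamma\in\N(x,y)\setminus\Omega(F)$, then $\gamma_v\notin\Omega(F_v)$ for every $v$. So either $\gamma\in\N'(x,y)$, or $\gamma$ has non-zero type at more than $i/2$ points of $\Sc'$. In the second case, more than $i/2$ of the places counted in \eqref{eq:modifications} are fixed. Such $\gamma$ also form a set of dimension at most $\Delta-i/2+O(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:poisson}}
From now on we take $h=s+O(1)$. Fix an effective divisor $D_0$ of degree greater than $2g-2$. Let $H^+\subset H(\A)$ be the subgroup in which the coordinate of each root $\alpha$ has poles bounded by $|\mathrm{ht}\,\alpha|D_0$. Filtering by height and using $H^1(\OO(iD_0))=0$ for $i\geqslant1$, we get $H(\A)=H(F)H^+$.

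The group $\Gamma=H(F)\cap H^+$ is unipotent, and $\Xi=H^+/H^0$ is an affine space. By Riemann--Roch,
\[
\dim\Gamma-\dim\Xi=(n-r)(1-g-s).
\]
Let $Y$ be the set of pairs $(\xi,\gamma)$ with $\xi\in\Xi$ and $\gamma\in\N(\xi)\cap\Omega(F)$. By Theorem \ref{thm:invariance} and Lemma \ref{lem:cells},
\[
f(1,1)\approx[Y]\,\LL^{-\Delta-\dim\Xi}.
\]

Write $\gamma=\eta\cdot\tau$ with $\eta\in H(F)$ and $\tau\in T(F)$. The map
\[
Y\longrightarrow\mathscr Z,\qquad(\xi,\gamma)\longmapsto(\tau,H^0\xi^{-1}\eta)
\]
is surjective, because $H(\A)=H^+H(F)$. Its fibres are the orbits of $\Gamma$, acting freely on $(\xi,\eta)$ by left multiplication. Torsors under $\Gamma$ over fields are trivial, so $[Y]=\LL^{\dim\Gamma}[\mathscr Z]$. We obtain
\begin{equation}\label{eq:poisson}
f(1,1)\approx\LL^{(n-r)(1-g)}\cdot\LL^{-(n-r)s-\Delta}[\mathscr Z],
\end{equation}
which is Theorem \ref{thm:poisson}. \qed

\section{Analysis of the sum over the torus}\label{sec:torus}

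What remains is close to the toric case \cite{Fai25b,BF26}. We extract one zeta factor for each $D\in\D$ and apply Riemann--Roch. Put $\C^\circ=\C\setminus\Sc$.

\subsection{The local factors}
Let $-\sum_Da_DD$ be the divisor of the product of the invariant volume forms of $H$ and $T$, seen as a form on $\Omega$. Then $\Delta=\mathbf a\cdot\delta$, where $\mathbf a=(a_D)$.

For $\nn\in\NN^\D$, let $X_\nn$ be the set of arcs with contact orders $\nn$. It is stable under $H(k[[t]])$ and $T(k[[t]])$. Put
\[
I_\nn=H(k[[t]])\big\backslash\big\{\eta\in H(k((t))):\eta\cdot t^{\pi(\nn)}\in X_\nn\big\}.
\]
The change of variables formula gives
\begin{equation}\label{eq:volume}
\vol X_\nn=(1-\LL^{-1})^r\,[I_\nn]\,\LL^{-\mathbf a\cdot\nn}.
\end{equation}

\begin{lemma}\label{lem:factor}
The series
\[
P(\TT)=\prod_{D\in\D}(1-\LL^{-1}T_D)\cdot\sum_\nn[I_\nn]\LL^{-\mathbf a\cdot\nn}\TT^\nn
\]
satisfies the hypothesis of \textup{(E3)}, and $P(\mathbf 1)=(1-\LL^{-1})^b[X]\LL^{-n}$.
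\end{lemma}

\begin{proof}
The constant term is $1$, since $I_0$ is a point. The split solvable group $TU\times TU^-$ has finitely many orbits in the spherical variety $X$ \cite{Bri86}. It therefore has a dense orbit in each of the geometrically irreducible divisors $D\in\D$. By \cite{Ros63}, this orbit is a product of affine lines and copies of $\Gm$. So $[D]=\LL^{n-1}+O(\LL^{n-2})$, and
\[
\vol X_\nn=\LL^{-1}+O(\LL^{-2})\qquad\text{for }|\nn|=1 .
\]
Together with \eqref{eq:contact} and \eqref{eq:volume}, this shows that each non-constant coefficient of $P$ is both $O(\LL^{-2})$ and $O(\LL^{-\varepsilon|\nn|})$. It is therefore $O(\LL^{-1-\varepsilon|\nn|/2})$.

Finally $\sum_\nn\vol X_\nn=[X]\LL^{-n}$ and $|\D|=b+r$, which gives the value of $P(\mathbf 1)$.
\end{proof}

\subsection{Principal divisors}
Let $T^0$ be the kernel of $T(\OO_\Sc)\to T(\Sc)$, where $\OO_\Sc$ is the product of the completed local rings at the points of $\Sc$. Put
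\[
\mathfrak r=\frac{[\Pic^0(\C)]\,\LL^{1-g}}{\LL-1}\cdot\frac{[\Hom(\Sc,\Gm)]}{\LL^s}.
\]

\begin{lemma}\label{lem:abel}
Over an extension $K$ of $k$, let $\tau_0\in T(F_\Sc)$, let $E$ be an $\mathcal X_*(T)$-valued divisor on $\C^\circ$, and let $\dd\in\NN^\D$. Assume that
\[
\deg\divv\tau_0+\deg E+\pi(\dd)=0.
\]
Let $A(\tau_0,E,\dd)$ be the variety of pairs $(\tau,E')\in T(F)\times\Sym^\dd\C^\circ$ such that $\tau\in T^0\tau_0$ and $\divv(\tau)|_{\C^\circ}=E+\pi(E')$. Then
\[
[A(\tau_0,E,\dd)]\,\LL^{-|\dd|}=\LL^{r(1-g-s)}\mathfrak r^b+O\big(\LL^{-\min_Dd_D+O(h)}\big).
\]
\end{lemma}

\begin{proof}
This variety has dimension at most $|\dd|+r$. So we may assume $d_D\geqslant2g-1+s$ for all $D$.

Let $\Pic(\C,\Sc)$ classify line bundles trivialised along $\Sc$, and let $J_\Sc$ be its neutral component. Thanks to the divisor of degree one, all components are isomorphic to $J_\Sc$, and points over fields are represented by line bundles.

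A suitable $\tau$ exists if and only if $\pi(E')$ has a prescribed class in $\mathcal X_*(T)\otimes\Pic(\C,\Sc)$. The sequence \eqref{eq:exact} splits. So the classes of $E'$ satisfying this condition form a variety isomorphic to $J_\Sc^b$.

Suppose $s>0$. Then $\tau$ is unique, and the effective divisors on $\C^\circ$ in a class of degree $d_D$ form an affine space of dimension $d_D+1-g-s$. Therefore
\[
[A(\tau_0,E,\dd)]=[J_\Sc]^b\,\LL^{|\dd|+(b+r)(1-g-s)}.
\]
We conclude using $(\LL-1)[J_\Sc]=[\Pic^0(\C)][\Hom(\Sc,\Gm)]$.

If $s=0$, then $\tau$ is unique up to $T$, and the class is $(\LL-1)^r[\Pic^0(\C)]^b\prod_D[\PP^{d_D-g}]$. This gives the same estimate.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
For $\nn_0\in\NN^\D$, let $W_{\nn_0}\subset X(\OO_\Sc)$ be the set of arcs which satisfy $W$ and have total contact orders $\nn_0$. We regard it as a set of arcs on a Weil restriction of $X$. By \eqref{eq:contact},
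\[
\vol W_{\nn_0}=O(\LL^{-\varepsilon|\nn_0|}),\qquad\sum_{\nn_0}\vol W_{\nn_0}=[W]\LL^{-ns}.
\]

Let $H^0_\Sc$ be the component of $H^0$ at $\Sc$. For $\tau_0\in T(F_\Sc)$, put
\[
w_{\nn_0}(\tau_0)=\LL^{-(n-r)s-\mathbf a\cdot\nn_0}\,\big[H^0_\Sc\backslash\{\eta\in H(F_\Sc):\eta\cdot\tau_0\in W_{\nn_0}\}\big].
\]
Conjugation by $T^0$ on $U(F_\Sc)$ shows that this class depends only on $\tau_0$ modulo $T^0$. The group $T^0$ has volume $\LL^{-rs}$. So, as in \eqref{eq:volume},
\begin{equation}\label{eq:atS}
\sum_{\tau_0\in T(F_\Sc)/T^0}w_{\nn_0}(\tau_0)=\LL^{rs}\vol W_{\nn_0}.
\end{equation}
Up to a power of $\LL$, the left-hand side is the class of a variety. So \eqref{eq:atS} also bounds the dimension of that variety.

We now fibre $\mathscr Z$ according to $\tau$ and to the divisors of contact on $\C^\circ$. A closed point $v\in\C^\circ$ with contact orders $\nn_v$ contributes to the fibre a Weil restriction of $I_{\nn_v}$, after a choice of local parameter. By (E1), these contributions are the fibres of the Euler product of $\sum_\nn[I_\nn]\LL^{-\mathbf a\cdot\nn}\TT^\nn$, up to the normalising powers of $\LL$.

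Let $Q_\nn$ be the coefficients of the Euler product of $P$. The Euler product of $\prod_D(1-\LL^{-1}T_D)^{-1}$ has coefficients $\LL^{-|\dd|}[\Sym^\dd\C^\circ]$. By (E2) and Lemma \ref{lem:pointwise},
\[
\LL^{-(n-r)s-\Delta}[\mathscr Z]=
\sum_{\nn_0+\nn+\dd=\delta}\ \sum_{\tau_0}\ \sum_{E\in\Sym^\nn\C^\circ}
w_{\nn_0}(\tau_0)\,Q_{\nn,E}\,[A(\tau_0,\pi(E),\dd)]\,\LL^{-|\dd|}.
\]

The degree condition of Lemma \ref{lem:abel} holds because $\pi(\delta)=0$. By that lemma, \eqref{eq:atS} and (E3), the term indexed by $(\nn_0,\nn,\dd)$ equals
\[
\LL^{r(1-g)}\,\mathfrak r^b\,\vol(W_{\nn_0})\,Q_\nn+O\big(\LL^{-\varepsilon(|\nn_0|+|\nn|)-\min_Dd_D+O(h)}\big).
\]
Since $|\nn_0|+|\nn|+\min_Dd_D\geqslant d(\delta)$, the error is $\approx0$. The pairs $(\nn_0,\nn)$ missing from the sum satisfy $|\nn_0|+|\nn|>d(\delta)$, so their main terms are also $\approx0$. Summing over all pairs and using Lemma \ref{lem:factor}, we find
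\[
\LL^{-(n-r)s-\Delta}[\mathscr Z]\approx
\LL^{r(1-g)}\,\mathfrak r^b\,\frac{[W]}{\LL^{ns}}\prod_{v\in\C^\circ}(1-\LL^{-1})^b\frac{[X]}{\LL^n}.
\]
With \eqref{eq:poisson}, this gives $f(1,1)\approx\mathfrak c(W)$. \qed

\begin{cor}
For $d(\delta)$ large enough, $\Hom^\delta(\C,X)_G$ is geometrically irreducible of dimension $\delta\cdot\omega_X^{-1}+n(1-g)$.
\end{cor}

\begin{proof}
Take $\Sc=\varnothing$ in Theorem \ref{thm:main} and compare the leading terms of the Poincar\'e polynomials. The moduli space has the stated dimension, and exactly one geometric component of that dimension. By deformation theory, no component has smaller dimension.
\end{proof}

\end{document}
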